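# Highly symmetric LDPC codes approach the Singleton bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaufman and Wigderson asked how good a symmetric LDPC code can be. We show that over large constant-size fields, symmetry and sparsity cost nothing. For every rate $R$ and every $\varepsilon>0$, we construct linear codes of rate at least $R$ and relative distance at least $1-R-\varepsilon$, defined by the translates of one bounded-weight check under a simply transitive group. The same method gives explicit LDPC codes that are linear over their constant-size alphabet and achieve list-decoding capacity with optimal list size.

## 1. Introduction

A family of linear codes $C\subseteq\mathbb F^X$ is *highly symmetric* if a group acts transitively on $X$ and $C^\perp$ is spanned by the orbit of one vector of bounded weight. Such codes are LDPC. Kaufman and Wigderson [KW] asked how close they can come to the "gold standards" of coding theory. Throughout, *linear* means linear over the alphabet itself, and *explicit* means constructible deterministically in time polynomial in the length.

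### Previous results

Kaufman and Lubotzky [KL] constructed the first highly symmetric codes with constant rate and relative distance. Becker [Be] studied simply transitive examples, and Li [Li] recently constructed transitive good locally testable codes. The analysis in [KL] turns a local code of rate $R_0$ and relative distance $\delta_0$ into a code of rate $2R_0-1$ and relative distance about $\delta_0^2$. Even over a large alphabet, it gives relative distance at most about $((1-R)/2)^2$.

The optimal value is the Singleton bound $1-R$. Over constant-size alphabets, it is approached by three kinds of codes.

* Algebraic-geometry codes, which can be transitive [St] but are not known to be LDPC in this regime.
* Random LDPC codes [MRRSW], which are neither explicit nor symmetric.
* The expander codes of Alon, Edmonds and Luby [AEL]. Their symbols are vectors, and they are linear only over a subfield.

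For list decoding, the optimal radius for list size $L$ is $\frac L{L+1}(1-R)$ [ST]. It is approached by random linear and randomly punctured Reed–Solomon codes [AGGLZ], and by explicit codes with vector symbols, including LDPC codes [JMST, JS]. Reed–Solomon codes over prime fields were recently shown to achieve capacity with polynomial list size [BCPZZ, Je], but their alphabets grow with the length.

### New results

Fix a prime $p$, a rate $R\in(0,1)$ and $\varepsilon>0$.

**Theorem 1.** *There are a finite field $\mathbb F$ of characteristic $p$, an integer $w$, and an explicit infinite family of finite groups $\mathcal G$ and linear codes $C\subseteq\mathbb F^{\mathcal G}$ such that:*

1. *$C$ has rate at least $R$ and relative distance at least $1-R-\varepsilon$;*
2. *$C^\perp$ is spanned by the left translates of one vector of weight at most $w$.*

**Theorem 2.** *For every $L\ge1$ there are a finite field $\mathbb F$ of characteristic $p$ and an explicit infinite family of linear LDPC codes $C\subseteq\mathbb F^N$ of rate at least $R$ such that*
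$$\sum_{a=0}^L\operatorname{dist}(c_a,y)>L(1-R-\varepsilon)N$$
*for all distinct $c_0,\dots,c_L\in C$ and all $y\in\mathbb F^N$. In particular, $C$ is list-decodable to radius $\frac L{L+1}(1-R-\varepsilon)$ with list size $L$.*

Theorem 1 gives the optimal answer to the question of [KW] over large alphabets. To my knowledge, even without symmetry, no explicit linear LDPC codes near the Singleton bound were known over constant-size fields. Likewise, Theorem 2 appears to be new even without the LDPC property.

The fields are independent of the length but very large. We do not determine the optimal binary tradeoff or give an efficient error decoder. The codes of Theorem 2 are not claimed to be symmetric.

### Method

We start with a code laid out as in [AEL], and apply the same matrix $M$ to each of its vector symbols. For each fixed erasure pattern, *some* $M$ corrects that pattern. A determinant argument shows that one fixed $M$, with entries of large constant algebraic degree, then leaves only a small space of solutions for *every* pattern.

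To exclude these last solutions, we multiply by an auxiliary code $D$ of constant rate. This turns one solution into a large space of solutions of a slightly weaker system, which gives a contradiction.

We write $V_E$ for the extension of scalars of a space $V$ to a field $E$.

## 2. The twisting lemma

Let $F$ be a finite field, $G$ a finite group and $I$ a finite set. We call the sets $\{g\}\times I$ *fibres*. Functions $d\in F^G$ act on $F^{G\times I}$ by $(dy)(g,j)=d(g)y(g,j)$. Endomorphisms of $F^I$ act on each fibre. These two actions commute.

**Lemma 3.** *Let $D\subseteq F^G$ be a left-invariant subspace with $\dim D\ge c|G|>0$. Let $B,B'\subseteq F^{G\times I}$ be subspaces with $D\cdot B\subseteq B'$. Let $M(t)=\sum_{a=1}^v t_aM_a$, where $M_a\in\operatorname{End}(F^I)$. Choose a finite field $\mathbb F=F(\alpha_1,\dots,\alpha_v)$ in which each $\alpha_a$ has degree at least $e>v|I|/c$ over $F(\alpha_1,\dots,\alpha_{a-1})$.*

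*Let $V=\bigoplus_{g\in G}V_g$, for subspaces $V_g\subseteq F^I$. Suppose that, for some extension $E/F$ and some $t^0\in E^v$, no nonzero $x\in V_E$ satisfies $M(t^0)x\in B'_E$. Then no nonzero $x\in V_{\mathbb F}$ satisfies $M(\alpha)x\in B_{\mathbb F}$.*

Note that $t^0$ may depend on $V$, whereas $\alpha$ depends on neither $V$ nor $|G|$.

*Proof.* Suppose such an $x$ exists. Let $T\subseteq G$ index the fibres on which it is nonzero. The space $V_T=\bigoplus_{g\in T}V_g$ has dimension $r\le|I||T|$. Let $A(t)$ be the matrix of the map from $V_T$ to $F^{G\times I}/B'$ induced by $M(t)$. Its entries are linear forms in $t$, and by hypothesis it has rank $r$ over $F(t)$.

Substitute $t_a=\alpha_a$ for $a=1,\dots,v$ in turn. Suppose the rank drops by $j$ at step $a$. Before that step, take a nonzero minor of maximal size. It is a polynomial in $t_a$ of degree at most $r$ over
$$F(\alpha_1,\dots,\alpha_{a-1})(t_{a+1},\dots,t_v).$$
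It vanishes to order at least $j$ at $\alpha_a$, and hence at each of the at least $e$ conjugates of $\alpha_a$. Thus $j\le r/e$. Summing over the steps gives
$$\dim\ker A(\alpha)\le vr/e<c|T|.$$

On the other hand, $dx\in\ker A(\alpha)$ for every $d\in D_{\mathbb F}$. These vectors form a space of dimension $\dim(D|_T)$. A random translate of an information set of $D$ meets $T$ in at least $c|T|$ points on average. So $\dim(D|_T)\ge c|T|$, a contradiction. ∎

Counting the zeros of a determinant with multiplicity is familiar from subspace designs [GK]. Multiplying by an auxiliary code is familiar from the error-correcting pairs of Pellikaan and Kötter.

## 3. Low-degree Tanner codes have constant rate

Our code $D$ must have constant rate although its local codes have very low rate, so counting constraints is useless. This difficulty was highlighted in [DLZ], and was recently overcome for particular complexes [LLHL, GJ, Li]. We need many directions of our own choosing, so we prove a general statement.

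**Theorem 4.** *Let $0<\theta<1$ and $r\ge1$. Let $Q$ be a prime power with $Q-1\ge4r/\theta$, and put $q=Q^r$. Let $N_1,\dots,N_r\in\operatorname{Mat}_\ell(\mathbb F_q)$ satisfy $N_i^2=0$, and put*
$$u_i(s)=1+s^{Q^{r-i}}N_i\qquad(s\in\mathbb F_q).$$
*Let $G\le GL_\ell(\mathbb F_q)$ contain all $u_i(s)$. Let $D$ be the space of functions $d:G\to\mathbb F_q$ such that, for all $g$ and $i$, the map $s\mapsto d(gu_i(s))$ is a polynomial of degree at most $\theta q$. Then*
$$\dim D\ge\frac{(\theta/2)^r}{r!}\,|G|.$$

The algebra below is modelled on Lang's map and Drinfeld's shtukas. Step 2 is an elementary analogue of Fontaine's ramification bound. No results from those theories are used.

*Proof.* Each constraint lies within a left coset of $G$. So the space for $GL_\ell(\mathbb F_q)$ is a direct sum of copies of the space for $G$, and we may assume $G=GL_\ell(\mathbb F_q)$.

**Step 1: an algebra.** Write $g^{(Q)}$ for the entrywise $Q$-th power of a matrix. Put $y_i(x)=1+xN_i^{(Q^i)}$, so that $y_i(x)y_i(x')=y_i(x+x')$. Let $\Lambda=\mathbb F_q[x_1,\dots,x_r]$. Let $\mathcal A$ be the commutative $\Lambda$-algebra generated by the entries of $\ell\times\ell$ matrices $g_i$, $i\in\mathbb Z/r$, subject to
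$$g_i=g_{i-1}^{(Q)}\,y_i(x_i).\tag{1}$$
The *degree* of an element of $\mathcal A$ is the least total degree of a polynomial representing it.

Written as $g_{i-1}^{(Q)}=g_iy_i(-x_i)$, the relations have pairwise coprime leading monomials, so they form a Gröbner basis. Hence $\mathcal A$ is free over $\Lambda$, with basis the monomials in the matrix entries whose exponents are all less than $Q$. Rewriting in this basis does not increase degree.

The Jacobian of (1) with respect to the matrix entries is the identity. So $\mathcal A$ is étale over $\Lambda$, and in particular reduced. Setting $x=0$ leaves only the equation $g_0^{(q)}=g_0$. Thus $\mathcal A/(x)$ is the algebra of functions on $\operatorname{Mat}_\ell(\mathbb F_q)$.

Taking determinants in (1) gives $(\det g_0)^q=\det g_0$, so $(\det g_0)^{q-1}$ is idempotent. The direct summand $\mathcal B=(\det g_0)^{q-1}\mathcal A$ has rank $|G|$ over $\Lambda$, as one sees at $x=0$. Let $\mathcal B_{\le m}$ consist of its elements of degree at most $m$. Multiplying $|G|$ independent elements by monomials in $x$ shows that, for some $m_0$ and all $m\ge m_0$,
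$$\dim\mathcal B_{\le m}\ge|G|\binom{m-m_0+r}{r}.\tag{2}$$

**Step 2: Taylor expansion.** Put $\kappa=2/(Q-1)$. Define matrices $h_i$ over $\Lambda[[\xi_1,\dots,\xi_r]]$ by
$$h_i=y_i(-x_i)\,h_{i-1}^{(Q)}\,y_i(x_i)\,y_i(\xi_i).$$
Iteration from $h_i=1$ converges $\xi$-adically to a solution.

Every monomial $x^b\xi^a$ in $h_i-1$ satisfies $|b|\le\kappa(|a|-1)$. The iteration preserves this property, because conjugation adds at most $2$ to the degree in $x$, and
$$Q\kappa(|a|-1)+2=\kappa(Q|a|-1).$$

The substitution $x_i\mapsto x_i+\xi_i$, $g_i\mapsto g_ih_i$ respects (1). It therefore defines a homomorphism $\mathcal A\to\mathcal A[[\xi]]$ that is the identity modulo $\xi$. Let $\partial_af$ be the coefficient of $\xi^a$ in the image of $f$. Then
$$\deg\partial_af\le\deg f+\kappa|a|.\tag{3}$$

Let $P$ be a power of $Q$, and let $\Omega=\{0,\dots,P-1\}^r$. The image of $f^P$ is congruent to $f^P$ modulo $(\xi_1^P,\dots,\xi_r^P)$. Hence
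$$\partial_a(f^Px^b)=\binom ba f^Px^{b-a}\qquad(a\in\Omega).\tag{4}$$

**Step 3: counting.** Define the subspace
$$W=\{f\in\mathcal B:\deg f^P\le\theta P\}.$$
By (1), $\mathcal A$ is generated over $\Lambda$ by $Q$-th powers, and by iteration also by $P$-th powers. So every element of $\mathcal B$ can be written as $\sum_{b\in\Omega}f_b^Px^b$ with $f_b\in\mathcal B$.

Fix a total order $\preceq$ on $\Omega$ refining total degree, and put $m=\lfloor\theta P/2\rfloor$. Filter $\mathcal B_{\le m}$ by the subspaces of elements that have such an expression using only $b\preceq a$. By (4), on the $a$-th subspace the map $\partial_a$ extracts $f_a^P$. Its kernel is therefore the preceding subspace.

By (3), $\deg f_a^P\le m+\kappa rP\le\theta P$, so $f_a\in W$. Each of the $P^r$ successive quotients thus has dimension at most $\dim W$. With (2), as $P\to\infty$,
$$\dim W\ge P^{-r}\dim\mathcal B_{\le m}\ge\Big(\frac{(\theta/2)^r}{r!}-o(1)\Big)|G|.$$

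**Step 4: setting $x=0$ embeds $W$ in $D$.** Suppose $f\in W$ vanishes on $G$. Since $f\in\mathcal B$, it also vanishes on singular matrices, so $f\in(x)\mathcal A$.

Consider the matrix over $\Lambda$ of multiplication by $f^P$ in the monomial basis of $\mathcal A$. Its entries lie in $(x)^P$. The entry in row $\mu$ and column $\mu'$ has degree at most $\theta P+\deg\mu'-\deg\mu$. Every principal $j\times j$ minor therefore lies in $(x)^{jP}$ and has degree at most $j\theta P<jP$, so it is zero. Thus $f^P$ is nilpotent, and $f=0$.

Finally, fix $\gamma\in G$ and $i$. Define a homomorphism $\mathcal A\to\mathbb F_q[z]$ by sending $x_i$ to $z-z^q$, the other $x_j$ to $0$, and
$$g_{i+j}\mapsto\gamma^{(Q^{i+j})}\big(1+z^{Q^j}N_i^{(Q^{i+j})}\big)\qquad(0\le j<r).$$
This respects (1). At $z=s\in\mathbb F_q$ it gives the point $x=0$, $g_0=\gamma u_i(s)$. Every generator maps to a polynomial of degree at most $q$. For $f\in W$, the image of $f^P$ has degree at most $\theta Pq$, so the image of $f$ has degree at most $\theta q$. Hence $f|_G\in D$. ∎

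## 4. The common setup

We may assume $R+\varepsilon<1$. Fix $\eta\le\varepsilon/20$ with $1/\eta$ an integer, and put $\beta=\eta^5/2$. Each construction then chooses, in this order:

* a large perfect square $k$, and a positive $\theta\le\eta/(pk)$;
* $q=Q^{k+4}$, where $Q$ is a power of $p$ with $Q-1\ge4(k+4)/\theta$ and $8q^{-1/2}\le\min(k^{-1/2},\eta^4/2)$;
* a large multiple $n$ of $k/\eta$;
* a finite field $F\supseteq\mathbb F_q$ containing the evaluation points and roots of unity used below.

The only growing parameter is $\nu$, and
$$G=SL_4(\mathbb F_{q^\nu}),\qquad\mathbb F_{q^\nu}=\mathbb F_q[\tau],\quad\tau\ne0.$$

### Expansion

For a subgroup $X$ of a finite group, let $P_X$ average complex functions over the cosets $gX$. Let $\|\cdot\|_0$ denote the operator norm on functions of mean zero. We use two standard facts.

**(E1)** If $j$ orthogonal projections have pairwise products of norm at most $\lambda$, then their average has norm at most $1/j+\lambda$.

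**(E2)** Suppose $\|P_XP_{X'}\|_0\le\lambda$, and a nonempty set $T$ has density at least $a$ in every coset of $X$ or $X'$ that it meets. Then $T$ has density at least $a^2-\lambda$.

The first follows by bounding the block Gram matrix. The second follows from $\langle P_X1_T,P_{X'}1_T\rangle\ge a^2|T|$.

Consider the following groups of elementary matrices:
$$X_1=e_{12}(\mathbb F_q),\quad X_2=e_{23}(\mathbb F_q),\quad X_3=e_{34}(\mathbb F_q),\quad X_4=e_{41}(\tau\mathbb F_q).$$
Applying $[e_{ij}(a),e_{jl}(b)]=e_{il}(ab)$ along the cycle $1\to2\to3\to4\to1$ produces all $e_{ij}(c\tau^t)$ with $i\ne j$, $c\in\mathbb F_q$ and $t\ge1$. So the $X_i$ generate $G$.

**Lemma 5.** *(a) $\|P_{X_1X_3}P_{X_2X_4}\|_0\le8q^{-1/2}$.*

*(b) There are explicit subgroups $U_1,\dots,U_k\le G$, each of the form $1+\mathbb F_qN$ with $N\neq0$ and $N^2=0$, such that $\|\frac1k\sum_iP_{U_i}\|_0\le5k^{-1/2}$.*

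Part (a) is the angle argument of Dymara–Januszkiewicz and Ershov–Jaikin-Zapirain, applied to the groups of [KO].

*Proof.* (a) Write $P_i=P_{X_i}$, $L_i=1-P_i$ and $\lambda=q^{-1/2}$. The pairs $X_1,X_3$ and $X_2,X_4$ commute. Each other pair $X_i,X_j$ generates a Heisenberg group of order $q^3$. In its irreducible representations of dimension greater than one, the two fixed spaces are lines whose angle has cosine $\lambda$. Hence $\|P_iP_j-P_{\langle X_i,X_j\rangle}\|\le\lambda$. This gives
$$\|[P_i,P_j]\|\le2\lambda,\qquad(L_i+L_j)^2\ge(1-\lambda)(L_i+L_j).$$
For $\Delta=\sum_iL_i$, expanding the square yields $\Delta^2\ge(1-2\lambda)\Delta$. Thus $\Delta\ge\frac12$ on functions of mean zero.

Let $f$ be a unit vector of mean zero, and put $v=P_1P_3P_2P_4f$. Then $L_1v=L_3v=0$. The commutator bound gives $\|L_2v\|,\|L_4v\|\le4\lambda$. Therefore $\frac12\|v\|^2\le32\lambda^2$, which proves (a).

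(b) Order the coordinates as $1,3,2,4$, and use $2\times2$ blocks. Let $K^+$ and $K^-$ be the upper and lower block unipotent groups whose off-diagonal block has the form
$$\begin{pmatrix}a&b\\\tau c&d\end{pmatrix},\qquad a,b,c,d\in\mathbb F_q.$$
Then $K^+\supseteq X_1X_3$ and $K^-\supseteq X_2X_4$. The group $SL_2(\mathbb F_q)$, embedded using scalar blocks, permutes $q+1$ conjugates of $K^+$ doubly transitively, and $K^-$ is among them. By (a), the projections of any two have product of norm at most $8\lambda$ on functions of mean zero.

Choose $\sqrt k$ of these conjugates. In each chosen $K\cong\mathbb F_q^4$, use the moment curve to choose $\sqrt k$ one-dimensional subspaces, any four of which span. These are the $U_i$. A nontrivial character of $K$ is trivial on at most three of its chosen subspaces. So the average of their projections is at most $P_K+3/\sqrt k$. Now (E1) gives the bound $4/\sqrt k+8\lambda\le5/\sqrt k$. ∎

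View $G$ inside $GL_{4\nu}(\mathbb F_q)$, and apply Theorem 4 to the $k+4$ subgroups $U_i$ and $X_i$. This gives each of them an additive parametrization $u(s)$. We call their left cosets *lines*. We obtain a left-invariant code $D\subseteq F^G$ whose words have degree at most $\theta q$ on every line. Its rate is at least a constant $c>0$ independent of $\nu$.

### Blocks

Partition $[n]$ into the residue classes $J_1,\dots,J_k$ modulo $k$. The *blocks* are the sets $gU_i\times J_i$. They partition $G\times[n]$, and each has size $b=qn/k$.

**Lemma 6.** *Let $Y:G\times[n]\to[0,1]$ and $f:G\to[0,1]$. Let $Y_i(g)$ be the average of $Y$ on $\{g\}\times J_i$, and put $\gamma=\mathbb E_{g,i}(Y_i(g)-f(g))_+$. The fraction of blocks on which the average of $Y$ exceeds $\mathbb Ef+\eta$ is at most $(\gamma+3k^{-1/4})/\eta$.*

*Proof.* The average of $Y$ on $gU_i\times J_i$ is at most
$$\mathbb Ef+|P_{U_i}f(g)-\mathbb Ef|+\big(P_{U_i}(Y_i-f)_+\big)(g).$$
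By Lemma 5(b), the middle term has mean square at most $5k^{-1/2}$. The last term has mean $\gamma$. Apply Markov's inequality. ∎

### Invariant Reed–Solomon checks

Let $\varphi(z)=z^{p^a}-z$, where $n\le p^a<pn$. Choose distinct roots $z_1,\dots,z_n$ of $\varphi$, and an additive map $\sigma:\mathbb F_q\to F$ with $\varphi(\sigma(s))=s$. The $qn$ points $\sigma(s)+z_j$ are distinct.

Let $U=\{u(s)\}$ be one of our $k+4$ subgroups, and let $J\subseteq[n]$. Define $Z(U,J,\ell)\subseteq F^{G\times[n]}$ by the equations
$$\sum_{s\in\mathbb F_q,\ j\in J}f(\sigma(s)+z_j)\,y(gu(s),j)=0\qquad(g\in G,\ \deg f<\ell).\tag{5}$$
Call a linear map *local* if its output over $g$ depends only on the fibres over the lines through $g$. The codes $Z$ have three properties.

**(Z1)** A codeword has weight $0$ or more than $\ell$ on each set $gU\times J$. This is the Vandermonde bound.

**(Z2)** $D\cdot Z(U,J,\ell)\subseteq Z(U,J,\ell-\eta b)$. Indeed, $d(gu(s))$ is a polynomial in $\sigma(s)+z_j$ of degree at most $\theta q\deg\varphi\le\eta b$.

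**(Z3)** If $q$ divides $\ell$, then $Z(U,J,\ell)$ is the common kernel of $\ell/q$ local $G$-equivariant maps to $F^G$.

To prove (Z3), let $\Pi(z)=\prod_s(z-\sigma(s))$, which is invariant under translation by $\sigma(\mathbb F_q)$. Use the left side of (5), as a function of $g$, with $f=\Pi(z)^j/z$ for $1\le j\le\ell/q$. Moving $g$ along its line translates $f$. By Lagrange interpolation, these translates span all polynomials of degree less than $\ell$.

Define the *outer codes*
$$O=\bigcap_{i=1}^4Z(X_i,[n],2\eta qn),\qquad O'=\bigcap_{i=1}^4Z(X_i,[n],\eta qn).$$
Then $D\cdot O\subseteq O'$, and $O$ has rate at least $1-8\eta$.

**Lemma 7.** *$O'$ has relative distance at least $\beta$.*

*Proof.* Let $T\subseteq G$ index the nonzero fibres of a nonzero codeword. By (Z1), $T$ has density at least $\eta$ in every $X_i$-line that it meets. So it has density at least $\eta^2$ in every coset of $X_1X_3$ or $X_2X_4$ that it meets. By (E2) and Lemma 5(a), $|T|\ge\eta^4|G|/2$. At least $|T|/q$ of the $X_1$-lines meet $T$, and each carries weight at least $\eta qn$. ∎

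## 5. Proof of Theorem 1

Choose $k$ with $3k^{-1/4}\le\beta\eta/2$, and put $\theta=\eta/(pk)$. Let $m\ne p$ be a sufficiently large prime with $m\equiv1\pmod{2k/\eta}$, and put $n=(m-1)/2$. Below, $o(1)$ refers to $m\to\infty$, uniformly in $q$, $\nu$ and the erasure pattern.

Choose a multiple $\delta$ of $\eta$ with $1-R-\varepsilon\le\delta\le1-R-15\eta$. Define
$$C_1=O\cap\bigcap_{i=1}^kZ(U_i,J_i,(\delta+2\eta)b),\qquad C_1'=O'\cap\bigcap_{i=1}^kZ(U_i,J_i,(\delta+\eta)b).$$
By (Z2), $D\cdot C_1\subseteq C_1'$. By (Z3), $C_1$ is the common kernel of $(\delta+10\eta)n$ local equivariant maps to $F^G$.

### 5.1 Construction

Let $H=PSL_2(\mathbb F_m)$ and $\mathcal G=G\times H$. Let $A=\{\mathbf n(a):a\in\mathbb F_m\}$ be the upper unipotent subgroup of $H$, and let $A^-=\mathbf w^{-1}A\mathbf w$ be the lower one. For each nonzero square $c\in\mathbb F_m$, let $\mathbf t(c)$ be the diagonal element with
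$$\mathbf t(c)\mathbf n(a)\mathbf t(c)^{-1}=\mathbf n(ca).$$
The upper triangular subgroup $H_0$ is the union of the $n$ cosets $\mathbf t(c)A$.

We will use the bound
$$\|P_AP_{A^-}\|_0\le m^{-1/2}.\tag{6}$$
To see it, lift to $SL_2$. Both coset spaces are then the set of nonzero vectors of $\mathbb F_m^2$, with incidence given by $\det(v,v')=1$. This graph is $m$-regular. Two distinct vectors on one side have one common neighbour if they are independent, and none otherwise. Hence its second singular value is at most $\sqrt m$.

For $y\in F^{\mathcal G}$, put $(\rho(h_0)y)(g,h)=y(g,hh_0)$. Let $\zeta\in F$ have order $m$. Identify $\mathbb F_m$ with $\{0,\dots,m-1\}$, and define
$$\hat y(g,h,\psi)=\sum_{a\in\mathbb F_m}\zeta^{a\psi}\,y(g,h\mathbf n(a))\qquad(\psi\in\mathbb F_m).$$

Fix a nonzero square $\chi_+$ and a nonsquare $\chi_-$ in $\mathbb F_m$. For $\chi\in\{\chi_+,\chi_-\}$, let $\psi_1<\dots<\psi_n$ be the elements with the same quadratic character as $\chi$. For $h\in H$, define $y^{h,\chi}\in F^{G\times[n]}$ by
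$$y^{h,\chi}(g,j)=\hat y\big(g,\ h\mathbf t(\psi_j/\chi),\ \psi_j\big).$$

Let $B\subseteq F^{\mathcal G}$ consist of the words $y$ such that, for all $g$ and $h$:

* **(a)** $\hat y(g,h,0)=0$;
* **(b)** $y^{h,\chi}\in C_1$ for both values of $\chi$;
* **(c)** $\hat y(g,h,\psi)=\widehat{\rho(\mathbf w)y}(g,h,\psi)=0$ for $1\le\psi\le2\eta n$.

Define $B'$ in the same way using $C_1'$. Then $D\cdot B\subseteq B'$.

Take $I=H$ and $M(t)=\sum_{h\in H}t_h\rho(h)$. Choose $\alpha$ and $\mathbb F$ as in Lemma 3. They do not depend on $\nu$. Our code is
$$C=\{x\in\mathbb F^{\mathcal G}:M(\alpha)x\in B_{\mathbb F}\}.$$

### 5.2 Rate and symmetry

Let $\Gamma_\psi$ be the space of functions $f:H\to F$ with $f(h\mathbf n(a))=\zeta^{-a\psi}f(h)$. These are left $H$-modules, and $F^H=\bigoplus_\psi\Gamma_\psi$. Right translation by diagonal elements identifies those whose indices have the same quadratic character. Thus
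$$F^H\cong\Gamma_0\oplus\Gamma_{\chi_+}^{\,n}\oplus\Gamma_{\chi_-}^{\,n}.\tag{7}$$

As functions of $h$, we have $\hat y(g,h,\psi)\in\Gamma_\psi$ and $y^{h,\chi}(g,j)\in\Gamma_\chi$. Therefore $B$ is the common kernel of local $\mathcal G$-equivariant maps of the following kinds:

* one map to $F^G\otimes\Gamma_0$, from (a);
* $(\delta+10\eta)n$ maps to each of $F^G\otimes\Gamma_{\chi_\pm}$, from (b);
* at most $4\eta n$ further maps to each of these two modules, from (c).

Since $\delta+14\eta<1$, (7) lets us combine them into one local equivariant map $\Phi:F^{\mathcal G}\to F^{\mathcal G}$ with kernel $B$. Its rank is at most $(\delta+14\eta+1/m)|\mathcal G|$.

It follows that $C=\ker(\Phi M(\alpha))$ has rate at least $R$. The rows of $\Phi M(\alpha)$ span $C^\perp$, and by equivariance they are the left translates of one row. By locality, that row has weight at most $w=(k+4)q|H|$.

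The construction is explicit. Apart from constant-size data, it needs only an irreducible polynomial of degree $\nu$ over $\mathbb F_q$, which exhaustive search finds in time polynomial in $|\mathcal G|$.

### 5.3 Distance

Fix $T\subseteq\mathcal G$ of density at most $\delta$, and let $V$ be the space of words supported on $T$. By Lemma 3, it suffices to find one operator $M(t^0)$, over any extension field, that maps no nonzero word of $V$ into $B'$.

**Spreading the support.** Let $f(g)$ be the density of $T$ in the fibre over $g$, so that $\mathbb Ef\le\delta$. For $h_0\in H$, let $\mu(g,h)$ be the density of $T$ in $\{g\}\times hAh_0$.

The group $H$ permutes the $m+1$ conjugates of $A$ doubly transitively. By (6) and (E1), the average of their projections has norm at most $2m^{-1/2}$ on functions of mean zero. We can therefore fix $h_0$ with
$$\mathbb E_{g,h}|\mu(g,h)-f(g)|^2\le2m^{-1/2}.$$
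Call a left coset $S$ of $H_0$ *good* if
$$\mathbb E_{g\in G,\,h\in S}|\mu(g,h)-f(g)|\le m^{-1/8}.$$
By Markov's inequality, all but a fraction $o(1)$ of the cosets are good.

**The operator.** Work over the Laurent series field $E=F((\pi))$. Define $\omega$ by
$$\widehat{\omega x}(g,h,\psi)=\pi^\psi\,\hat x(g,h,\psi)\qquad(0\le\psi<m).$$
By Fourier inversion, $\omega$ is an invertible linear combination of the operators $\rho(\mathbf n(a))$. So $\omega\rho(h_0)$ is invertible and has the form $M(t^0)$.

Suppose that $x\in V_E$ and $y=\omega\rho(h_0)x\in B'_E$. We must show that $y=0$.

**The word $y$ vanishes over every good coset.** Suppose $y$ is nonzero on $G\times S$, with $S$ good. Rescale so that this restriction has entries in $F[[\pi]]$ and has nonzero reduction $\bar y$ modulo $\pi$. For $h\in S$, conditions (a) and (b) of $B'$ involve only $G\times S$ and have coefficients in $F$. So $\bar y$ satisfies them.

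The word $x'=\rho(h_0)x$ is supported on a set of $\ell=m\mu(g,h)$ points of $\{g\}\times hA$. By Vandermonde, each $\widehat{x'}(g,h,\psi)$ with $\psi\ge\ell$ is an $F$-linear combination of those with index $\psi'<\ell$. In the corresponding relation for $\hat y$, each coefficient acquires a factor $\pi^{\psi-\psi'}$. Reducing modulo $\pi$ gives
$$\hat{\bar y}(g,h,\psi)=0\qquad\text{for }h\in S\text{ and }\psi\ge m\mu(g,h).\tag{8}$$

Fix $h\in S$ and $\chi$, and put $h_j=h\mathbf t(\psi_j/\chi)$. By (8), the word $\bar y^{h,\chi}\in C_1'$ is supported on
$$\mathcal E=\{(g,j):\psi_j<m\mu(g,h_j)\}.$$
The cosets $h_jA$ partition $S$. Since $S$ is good, the pairs $(g,j)$ with $\mu(g,h_j)>f(g)+m^{-1/16}$ have density at most $m^{-1/16}$.

The Pólya–Vinogradov inequality bounds sums of the quadratic character over intervals by $O(\sqrt m\log m)$. Hence $\psi_j=2j+O(\sqrt m\log m)$. All remaining pairs in $\mathcal E$ therefore satisfy $j/n\le f(g)+o(1)$.

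An initial interval of $[n]$ is evenly distributed among the classes $J_i$. So Lemma 6 applies to $Y=1_{\mathcal E}$ with $\gamma=o(1)$. The fraction of blocks in which $\mathcal E$ has density more than $\delta+\eta$ is at most $\beta/2+o(1)<\beta$.

By (Z1), $\bar y^{h,\chi}$ vanishes on all the other blocks. By Lemma 7, it is zero. This holds for every $h\in S$ and both $\chi$. Together with (a), it shows that every Fourier coefficient of $\bar y$ is zero, a contradiction.

**Conclusion.** The support of $y$ thus has density $o(1)$ in every fibre. By (c) and Vandermonde, it has at least $2\eta n+1\ge\eta m$ points in each coset of $A$ or $A^-$ that it meets. By (E2) and (6), it has density at least $\eta^2-m^{-1/2}$ in every fibre that it meets. For large $m$, these bounds force $y=0$.

Hence $C$ has no nonzero word of relative weight at most $\delta$. ∎

**Remark.** For fixed $p$, the parameters $k$, $Q$ and $m$ can be taken polynomial in $1/\varepsilon$, using Linnik's theorem for $m$. Both $w$ and $\log|\mathbb F|$ are then at most $2^{\operatorname{poly}(1/\varepsilon)}$.

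## 6. Proof of Theorem 2

We use the following result, at constant length only.

**Theorem [AGGLZ, Theorem 1.1].** *Let $0<\eta<1$ and $l\ge2$, and let $F'$ be a finite field with $|F'|\ge b_0+k_02^{10l/\eta}$. With probability at least $1-2^{-lb_0}$, the Reed–Solomon code of dimension $k_0$ on $b_0$ random distinct points of $F'$ has the following property. Any $l+1$ distinct codewords have total distance at least $l(b_0-k_0-\eta b_0)$ from any word.*

Put $K_0=1+2^{10L/\eta}$ and $K_1=(L+1)^{L+1}$. Choose $k$ with $3K_1k^{-1/4}\le\beta\eta/2$, and put
$$\theta=\min\{\eta/(pk),\ \eta/(4K_0)\}.$$
Fix $q$ as in Section 4, and let $R_0\in[R,R+\eta]$ be a multiple of $\eta$.

### 6.1 The local code

Take a large finite extension $F'/\mathbb F_q$. Choose a multiple $n'$ of $1/\eta$ with
$$|F'|/(4K_0)\le qn'\le|F'|/(2K_0).$$
Put $n=kn'$, so that $b=qn'$. We take $F'$ large enough that $K_1/\sqrt{n'}<\beta\eta/2$.

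Choose $b_0=(1+\eta)b$ random distinct points of $F'$, and put $k_0=(R_0+9\eta)b$. With probability tending to one as $|F'|\to\infty$, both of the following hold.

* The conclusion of the cited theorem holds for every $2\le l\le L$.
* Every fibre of the trace $F'\to\mathbb F_q$ contains at least $n'$ chosen points. This follows from Chebyshev's inequality.

Fix such a choice, and keep exactly $n'$ points $z(s,j)$ of each trace $s$. We claim that in the resulting code of length $b$, any $l+1$ distinct codewords and any word $y$ satisfy
$$\sum_{a=0}^l\operatorname{dist}(c_a,y)\ge l(1-R-12\eta)b\qquad(1\le l\le L).\tag{9}$$
For $l\ge2$, extend $y$ to the deleted points using $c_0$. Those points contribute at most $l\eta b$ to the total distance, so the sum is at least $l(b-k_0-2\eta b)$. For $l=1$, use the Reed–Solomon distance.

### 6.2 The global code

Take $F\supseteq F'$. Choose a base point $g$ on each $U_i$-line, and enumerate each $J_i$ by $[n']$. This identifies each block with the evaluation points, by $(gu_i(s),j)\mapsto z(s,j)$.

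Let $B$ consist of the words of $O$ given on each block by a polynomial of degree less than $(R_0+8\eta)b$. Let $B'$ consist of the words of $O'$ given on each block by a polynomial of degree less than $k_0$. Then $B$ has rate at least $R_0$.

The trace polynomial has degree $|F'|/q\le4K_0n'$. Multiplication by a word of $D$ therefore raises the degree on a block by at most $\theta q\cdot4K_0n'\le\eta b$. Hence $D\cdot B\subseteq B'$.

Let $M(t)$ be the generic $n\times n$ matrix. Choose $\alpha$ and $\mathbb F$ as in Lemma 3, with $e>n^3(L+1)/c$. Define
$$C=\{x\in\mathbb F^{G\times[n]}:M(\alpha)x\in B_{\mathbb F}\}.$$
This code has length $N=n|G|$ and rate at least $R$. Each check is supported over one line, each line carries boundedly many checks, and each $g$ lies on $k+4$ lines. So $C$ is LDPC. It is explicit, since the local code can be found by a search independent of $\nu$.

### 6.3 List decoding

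Suppose that distinct $c_0,\dots,c_L\in C$ and a word $y$ violate the theorem. We first make the reduction to weak partition connectivity used in [AGGLZ]. For each coordinate $v$, put $e_v=\{a:c_a(v)=y(v)\}$. For $S\subseteq\{0,\dots,L\}$, put
$$W(S)=\sum_v(|e_v\cap S|-1)_+.$$
The violation implies $W(\{0,\dots,L\})\ge L(R+\varepsilon)N$. Choose an inclusion-minimal $S$ with $|S|\ge2$ and $W(S)\ge(|S|-1)(R+\varepsilon)N$.

Let $\mathcal P$ be a partition of $S$ with at least two parts, and let $n_{\mathcal P}(v)$ count the parts that meet $e_v$. By minimality,
$$\sum_v(n_{\mathcal P}(v)-1)_+=W(S)-\sum_{S'\in\mathcal P}W(S')\ge(|\mathcal P|-1)(R+\varepsilon)N.$$
Thus the function
$$Y_{\mathcal P}(v)=1-\frac{(n_{\mathcal P}(v)-1)_+}{|\mathcal P|-1}\in[0,1]$$
has mean at most $1-R-\varepsilon$. There are at most $K_1$ such partitions.

Fix $a_0\in S$. Let $V$ be the space of tuples $(x_a)_{a\in S}$ of words such that $x_{a_0}=0$, and $x_a(v)=x_{a'}(v)$ whenever $a,a'\in e_v$. This space is defined over $F$ and is a direct sum over the fibres.

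The tuple $(c_a-c_{a_0})_{a\in S}$ is a nonzero element of $V_{\mathbb F}\cap C^S$. We apply Lemma 3 with $I=[n]\times S$ and the codes $B^S$ and $(B')^S$. To reach a contradiction, it suffices to find a permutation matrix $M$ with $MV\cap(B')^S=0$.

Apply one uniformly random permutation of $[n]$ to all fibres, moving the sets $e_v$ and the functions $Y_{\mathcal P}$ accordingly. The average of $Y_{\mathcal P}$ on $\{g\}\times J_i$ differs from its fibre average by at most $1/\sqrt{n'}$ in expectation.

Call a block *good* if every $Y_{\mathcal P}$ has average at most $1-R-\varepsilon+\eta$ on it. Apply Lemma 6 to each $Y_{\mathcal P}$, with $f$ its fibre average. For some permutation $M$, the fraction of blocks that are not good is at most
$$K_1\big(1/\sqrt{n'}+3k^{-1/4}\big)/\eta<\beta.$$

We claim that on a good block, local codewords of $B'$ satisfying the permuted equalities must all coincide. This is a statement about a linear system defined over $F'$, so it suffices to prove it over $F'$. If they do not all coincide, let $\mathcal P$ partition $S$ according to equality of the local codewords, and take one codeword from each part. At coordinate $v$, at least $\max(1,n_{\mathcal P}(v))$ of these agree. Their total distance from their plurality word is therefore at most
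$$(|\mathcal P|-1)\sum_{v\in\text{block}}Y_{\mathcal P}(v)\le(|\mathcal P|-1)(1-R-\varepsilon+\eta)b.$$
Since $\varepsilon\ge20\eta$, this contradicts (9).

Now let $(x_a)\in MV\cap(B')^S$. On every good block, each $x_a$ equals $x_{a_0}=0$. So each $x_a\in O'$ has relative weight less than $\beta$, and is zero by Lemma 7. ∎
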